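\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\bu}{\mathbf u}
\newcommand{\bk}{\mathbf k}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}

\title[KP solutions and steady water waves]{Genus two solutions of the KP equation and the existence of steady water waves}
\author{Claude}
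\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hexagonal patterns of permanent form seen on shallow water are modeled by the genus two solutions of the KP equation, and their X- and Y-shaped junctions by solitons from the totally non-negative Grassmannian. We show that these patterns occur in the Euler equations. More precisely, every real regular solution of genus two, symmetric or not and of any amplitude, is a long-wave limit of exact, smooth, steady, doubly periodic water waves without surface tension. First we prove that a nondegenerate doubly periodic KP wave persists in the water wave problem, in spite of small divisors. Next we prove that almost every solution of genus two is nondegenerate. Finally we deduce that, for generic parameters, a KP soliton is a limit of steady water waves if and only if it comes from a positroid cell of dimension at most two.
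\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The KP equation (throughout, KP-II) is the standard model for long gravity waves on shallow water which travel in nearly one direction. Two families of its solutions are commonly compared with real waves. The first consists of the line-solitons $u_A$, indexed by points $A$ of the real Grassmannian; see the survey \cite{Ko}. Kodama and Williams \cite{KW} proved that $u_A$ is regular exactly when $A$ is totally non-negative. The second consists of Krichever's theta function solutions \cite{Kr} of genus two, whose real regular members were classified by Dubrovin and Natanzon \cite{DN}. They describe doubly periodic, typically hexagonal, patterns moving without change of form, and they agree well with the experiments of \cite{HSS,HMSS}.

These theorems say which solutions of the model are free of singularities. They leave open whether the equations of fluid motion have steady waves of the same shapes. In genus one this is classical: solitary and cnoidal waves are limits of exact steady water waves \cite{FH,Li}. For two horizontal variables, the known justifications of the KP approximation (see \cite{La}) concern the initial value problem on a bounded interval of the slow time, and do not produce waves of permanent form.

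The obstacle is that doubly periodic gravity waves form a quasilinear small divisor problem. With surface tension there are no small divisors, and doubly periodic waves were constructed in \cite{RS,CN}. Without it, the basic results are those of Iooss and Plotnikov on deep water \cite{IP1,IP2}; earlier work of Plotnikov, described in \cite{IP1}, covers special parameters in finite depth. Feola, Montalto and Terracina \cite{FMT} recently constructed quasi-periodic traveling waves in finite depth. All of these gravity waves are perturbations of sums of \emph{linear} waves, with an amplitude which tends to zero at a fixed wavelength. In the KP regime the amplitude is comparable to the inverse square of the wavelength, and the profile is far from sinusoidal. In that regime there are existence results for a model equation \cite{PQ} and, under strong surface tension, for the lumps of KP-I (see \cite{GLLWY}). The persistence of one- and two-gap KP solutions of small amplitude is studied in \cite{LYY}. To our knowledge, no solution of genus two was known to be a limit of steady gravity waves.

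The main goal of this paper is to prove that all of them are. No symmetry with respect to the direction of propagation is assumed, and the KP solution may be of any size. By degenerating the curve, we also obtain the X-shaped solitons and the resonant Y-shaped solitons. For generic parameters, these and the trivial cases are the only solitons which are limits of steady waves.

The proof has two parts. The first is a persistence theorem for any nondegenerate doubly periodic KP wave. We take from Iooss and Plotnikov the reduction of the linearized problem to a scalar operator, the straightening of the streamlines as part of the unknown, and the resulting normal form (see also \cite{AM}). We combine these with the variation of eigenvalues in a parameter, as in \cite{MM,BB}, and with the separation of singular sites, as in \cite{CW}. The new points are that stretching the transverse period moves every small eigenvalue in the same direction, uniformly in the long-wave limit, and that an iteration with frozen derivative then requires only polynomial estimates.

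The second part is a proof that almost every solution of genus two is nondegenerate. The linearized KP operator has small divisors too, so analytic continuation from small amplitude is not available for real parameters. We carry it out for complex parameters, where the operator is Fredholm. We then return to real parameters through boundary values of Herglotz functions, a device from scattering theory \cite{Ya}.

The paper is arranged as follows. Section \ref{sec:back} gives background and states the main results (Theorem \ref{th:main} and Corollary \ref{cor:sol}). Section \ref{sec:app} constructs approximate steady waves, and Section \ref{sec:lin} inverts the linearized equations. Section \ref{sec:iter} proves the persistence theorem (Theorem \ref{th:persist}), and Section \ref{sec:nondeg} proves nondegeneracy (Theorem \ref{th:nondeg}). In Section \ref{sec:real} we put the two parts together.

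\section{Background on KP solutions and water waves}\label{sec:back}

\subsection{Solitons and solutions of genus two}
We write the KP equation as
\begin{equation}\label{KP}
(-4u_T+6uu_X+u_{XXX})_X+3u_{YY}=0 .
\end{equation}
Fix $\kappa_1<\dots<\kappa_n$ and let $\theta_j=\kappa_jX+\kappa_j^2Y+\kappa_j^3T$. A point $A\in Gr_{k,n}$ with Pl\"ucker coordinates $\Delta_I(A)$ gives the soliton
\[
u_A=2\p_X^2\ln\tau_A,\qquad
\tau_A=\sum_I\Delta_I(A)\prod_{i<j\text{ in }I}(\kappa_j-\kappa_i)\,\exp\sum_{i\in I}\theta_i .
\]
For generic $\kappa_j$, the function $u_A$ is regular on $\R^3$ if and only if $A\in(Gr_{k,n})_{\ge0}$ \cite[Theorem 12.1]{KW}.

Now let $\Gamma$ be an M-curve of genus two, that is, a smooth real curve with three ovals $\Gamma_0,\Gamma_1,\Gamma_2$. Choose $P_\infty\in\Gamma_0$ and a real local parameter $1/\kappa$ there, and take $\Gamma_1,\Gamma_2$ as $a$-cycles. Let $\omega_1,\omega_2$ be the holomorphic differentials with $a$-periods $2\pi i\delta_{jl}$. Their matrix of $b$-periods is $-B$, with $B$ real and positive definite. Let $iU,iV,iW\in i\R^2$ be the $b$-periods of the differentials of the second kind with zero $a$-periods and principal parts $d\kappa,d\kappa^2,d\kappa^3$. There is a real constant $C_0$, determined by these data, such that
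\begin{equation}\label{theta}
u=2\p_X^2\ln\vartheta(UX+VY+WT+z^0)+C_0,\qquad
\vartheta(z)=\sum_{k\in\Z^2}e^{-k\cdot Bk/2+ik\cdot z},
\end{equation}
solves \eqref{KP} for every $z^0\in\R^2$ \cite{Kr,Dub}. Poisson summation shows that $\vartheta>0$ on $\R^2$. By \cite{DN} these are the real regular theta function solutions of genus two. We call them simply the \emph{solutions of genus two}.

\subsection{The water wave equations}
Normalize gravity to $1$, and let the fluid occupy $-1<Z<\eta(x,y,t)$. Let $\psi$ be the value of the velocity potential on the surface. Put $G(\eta)\psi=(\Phi_Z-\nabla\eta\cdot\nabla\Phi)|_{Z=\eta}$, where $\Phi$ is the harmonic extension of $\psi$ with $\Phi_Z=0$ on the bottom. The irrotational Euler equations without surface tension are equivalent to
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t+\eta+\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)b^2=0,
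\end{equation}
where $b=(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)/(1+|\nabla\eta|^2)$; see \cite{La}.

\begin{definition}
A \emph{steady wave} is a smooth solution of \eqref{WW} for which $\eta$ and $\nabla\psi$ are doubly periodic in $(x,y)$ and move with a constant velocity. A solution $u$ of \eqref{KP} is \emph{realized by steady waves} if for every small $\e>0$ there is a steady wave such that, in the variables
\[
X=\e(x-t),\qquad Y=\e^2y,\qquad T=-\tfrac23\e^3t,
\]
we have $\frac32\e^{-2}(\eta,\psi_x,\psi_y)\to(u,u,0)$ locally uniformly on $\R^3$ as $\e\to0$.
\end{definition}

\begin{lemma}\label{lem:sym}
The set of solutions realized by steady waves is closed under locally uniform limits, translations, and the symmetries
\[
u\mapsto u(X+\gamma Y+\tfrac34\gamma^2T,\ Y+\tfrac32\gamma T,\ T),\qquad
u\mapsto C_0+u(X+\tfrac32C_0T,Y,T).
\]
\end{lemma}
\begin{proof}
Limits are handled by a diagonal argument. For the first symmetry, rotate the wave through the angle $\e\gamma$. For the second, put $\delta=\frac23C_0\e^2$. Multiply lengths by $1+\delta$, keeping the bottom fixed, multiply times by $(1+\delta)^{1/2}$, and add a uniform current $(\delta,0)$. These operations preserve steady waves, and they have the stated effects in the limit.
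\end{proof}

\subsection{Main results}

\begin{theorem}\label{th:main}
Every solution of genus two is realized by steady waves.
\end{theorem}

\begin{corollary}\label{cor:sol}
If $A$ lies in a positroid cell of $(Gr_{k,n})_{\ge0}$ of dimension at most two, then $u_A$ is realized by steady waves. If the $\kappa_j$ are algebraically independent over $\mathbb Q$, then no other $A\in Gr_{k,n}$ has this property.
\end{corollary}

These will follow from a more precise statement. Let $z\in\T^2=\R^2/2\pi\Z^2$. For independent vectors $U,V\in\R^2$ and $k\in\Z^2$, put
\[
\p_X=U\cdot\p_z,\quad \p_Y=V\cdot\p_z,\quad \xi=U\cdot k,\quad \ell=V\cdot k,\quad |k|=(\xi^2+\ell^2)^{1/2}.
\]
We call $U$ \emph{Diophantine} if $\inf_{k\ne0}|k|^2|\xi|>0$. This holds for almost every $U$. The words even and odd refer to $z\mapsto-z$.

\begin{definition}\label{def:profile}
A \emph{profile} is a smooth real odd solution $\varphi$ on $\T^2$ of
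\begin{equation}\label{profile}
\varphi_{XXXX}+3(\varphi_X^2)_X+3\varphi_{YY}-4a\varphi_{XX}=0,
\end{equation}
where $a\in\R$. Then $u=\varphi_X$, evaluated at $z=U(X+aT)+VY$, solves \eqref{KP}. The profile is \emph{nondegenerate} if $U$ is Diophantine and
\[
\LL v=v_{XXXX}+6(uv_X)_X+3v_{YY}-4av_{XX}
\]
maps the space of smooth odd functions onto itself. Since $\LL$ is symmetric, it then annihilates no nonzero odd distribution.
\end{definition}

\begin{theorem}\label{th:persist}
Let $\varphi$ be a nondegenerate profile, and let $r\ge100$ be an integer. For every sufficiently small $\e>0$ there are $\sigma,\rho\in[-1,1]$ and $\eta,\psi\in C^\infty(\T^2)$ with
\[
\eta=\tfrac23\e^2\varphi_X+O(\e^4),\qquad \psi=\tfrac23\e\varphi+O(\e^3)\qquad\text{in }H^r(\T^2),
\]
which give an exact solution of \eqref{WW} when evaluated at
\[
z=\e(U+\e^2\rho V)(x-ct)+\e^2(1+\e^2\sigma)Vy,\qquad c=1+\tfrac23a\e^2 .
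\]
\end{theorem}

\section{Approximate steady waves}\label{sec:app}

In Sections \ref{sec:app}--\ref{sec:iter} we fix $\varphi$ and $r$ as in Theorem \ref{th:persist}, and $\e$ is small. Constants may depend on $\varphi$ and $r$. They never depend on $\e$ or on the frequency scales $N$ and $K$ below.

We write $\|\cdot\|_j$ for the norm of $H^j(\T^2)$, and $\|\cdot\|=\|\cdot\|_0$. Let $\Pi_K$ be the projection onto the frequencies $|k|\le K$. Functions in its range have \emph{degree at most $K$}. We write $f\in\CC_j(K)$ if
\[
\|f\|_{C^n}\le C_nK^{\max(n-j,0)}\qquad\text{for all }n.
\]
For $j\ge1$ this class is preserved by products and by smooth nonlinear functions. It is also preserved by composition with, and inversion of, maps $z+f(z)$ with $f\in\CC_j(K)$ small in $C^1$. Differentiation lowers $j$ by one. The inverse of $\p_X$ on functions of mean zero lowers $j$ by at most four.

\subsection{The Dirichlet--Neumann operator}
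Put $\lambda=(\sigma,\rho)$ and $|\lambda|=\max(|\sigma|,|\rho|)$. On functions of $z$ the physical gradient is
\[
\nabla=(\p_x,\p_y)=\bigl(\e(\p_X+\e^2\rho\p_Y),\ \e^2(1+\e^2\sigma)\p_Y\bigr).
\]
On $\T^2\times[0,1]$, with last coordinate $\zeta$, let $\nabla^\e=(\e\p_X,\e^2\p_Y,\p_\zeta)$. Let $\A(z,\zeta)$ be a symmetric $3\times3$ matrix, possibly complex, which is uniformly close to the identity. Define $G_\A f$ to be the conormal derivative at $\zeta=1$ of the solution of
\begin{equation}\label{elliptic}
\nabla^\e\cdot\A\nabla^\e\Phi=0,\qquad \Phi|_{\zeta=1}=f,\qquad (\A\nabla^\e\Phi)_3|_{\zeta=0}=0 .
\end{equation}
For real $\A$ and $f$, the number $\langle G_\A f,f\rangle$ is the minimum of $\iint\nabla^\e\Phi\cdot\A\nabla^\e\Phi$ over all extensions $\Phi$ of $f$. The substitution $Z+1=(1+\eta)\zeta$ shows that $G(\eta)=G_\A$, where
\begin{equation}\label{matrix}
\nabla^\e\Phi\cdot\A\nabla^\e\Phi=(1+\eta)\Bigl|\nabla\Phi-\frac{\zeta\Phi_\zeta\nabla\eta}{1+\eta}\Bigr|^2+\frac{\Phi_\zeta^2}{1+\eta}.
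\end{equation}

\begin{lemma}\label{lem:DN}
The following hold uniformly in $\e$.
\begin{itemize}
\item[(a)] $G_\A\colon H^{j+1}\to H^{j-1}$ is a bounded holomorphic function of $\A$ on bounded subsets of $C^j$. If $\A\in\CC_j(K)$ and $f\in\CC_{j+1}(K)$, with $j\ge3$, then $G_\A f\in\CC_{j-3}(K)$.
\item[(b)] If $\A\in\CC_0(N)$, then for all $n$ and $k\neq l$,
\[
|\langle G_\A e^{il\cdot z},e^{ik\cdot z}\rangle|\le C_n(1+|k|)(1+|l|)(N/|k-l|)^n .
\]
\item[(c)] Let $\A$ be real, and let $\A$ and $E(z)$ be bounded in $C^{10}$. Put $\bk=(\e\xi,\e^2\ell,0)$ and
\[
\mathsf p(z,k)=\bigl(\A_{33}\,\bk\cdot\A\bk-(\A\bk)_3^2\bigr)^{1/2}\big|_{\zeta=1}.
\]
Then $\|G_\A(Ee^{ik\cdot z})-\mathsf p(z,k)Ee^{ik\cdot z}\|\le C$.
\end{itemize}
\end{lemma}
\begin{proof}
The Lax--Milgram lemma and the Poincar\'e inequality in $\zeta$ give $\|\nabla^\e\Phi\|\le C\|f\|_1$, with holomorphic dependence on $\A$. Testing against functions independent of $\zeta$ gives $\|G_\A f\|_{-1}\le C\|\nabla^\e\Phi\|$. Differentiating \eqref{elliptic} in $z$ and repeating these estimates proves (a).

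Translating $\A$ by $z'\in\R^2$ multiplies the matrix entry in (b) by $e^{i(k-l)\cdot z'}$. Differentiating $n$ times in $z'$, and using (a) with $j=0$, proves (b).

For (c) we use the $H^2$ estimate for \eqref{elliptic} with a source term, with all derivatives measured by $\nabla^\e$. It is obtained by differentiating tangentially, so it is uniform in $\e$, and it controls the conormal derivative in $L^2$. This settles the case $|\bk|\le1$. For $|\bk|\ge1$, start from $Ee^{ik\cdot z+(\zeta-1)\varpi}$, where $\A_{33}\varpi=\mathsf p-i(\A\bk)_3$ at $\zeta=1$. This solves the equation with frozen coefficients, and its conormal derivative is $(\mathsf pE+O(1))e^{ik\cdot z}$. Up to bounded terms, its residual is $|\bk|$ times a polynomial in $|\bk|(1-\zeta)$ times the same exponential. We remove the residual by a corrector of the same form, with prefactor $|\bk|^{-1}$, which vanishes at $\zeta=1$. After a cutoff near $\zeta=0$ the remaining residual is bounded, and the $H^2$ estimate applies.
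\end{proof}

\subsection{The equations and their linearization}
The horizontal velocity at the surface, relative to the wave, is $w=\nabla\psi-b\nabla\eta-(c,0)$. We have
\[
w\cdot\nabla=\e w_1(\p_X+s\p_Y),\qquad s=\e^2\rho+\e(1+\e^2\sigma)w_2/w_1 .
\]
Our unknown is $\bu=(\eta,\psi,h,\nu)$, where $\eta$ is even, $\psi$ and $h$ are odd, and $\nu$ is a number. We solve $F(\bu,\lambda)=0$, where
\begin{align*}
F_1&=G(\eta)\psi+c\eta_x,\\
F_2&=\eta-c\psi_x+\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)b^2,\\
F_3&=h_X+(s-\nu)(1+h_Y).
\end{align*}
The first two equations are \eqref{WW}. When $\nu=0$, the third says that the map $\Theta(z)=z+h(z)V$ straightens the surface streamlines. The function $F_1$ is odd, and $F_2,F_3$ are even.

We extend $F$ holomorphically to complex $\bu$ and $\lambda$. By Lemma \ref{lem:DN}(a), it is bounded with values in $H^{r-6}$ when $|\lambda|<2$ and $\bu$ lies in a small fixed ball of $H^r$. By the Cauchy estimates, the derivative $dF$ with respect to $\bu$ is therefore uniformly Lipschitz in $(\bu,\lambda)$ on slightly smaller sets, as an operator $H^r\to L^2$. If $\bu$ has degree at most $K$, then $b,w,s,F\in\CC_{r-6}(K)$. In particular,
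\begin{equation}\label{tail}
\|(1-\Pi_{K'})F(\bu,\lambda)\|\le C_n(K/K')^n\qquad\text{for all }n.
\end{equation}

Denote variations by dots. Put $v=\dot\psi-b\dot\eta$ and $\alpha=1+w\cdot\nabla b$. The variation of $G(\eta)\psi$ is $G(\eta)v-\dv(\dot\eta(\nabla\psi-b\nabla\eta))$; see \cite[Chapter 3]{La}. It follows that, at any point $\bu$,
\begin{equation}\label{lin}
\begin{gathered}
\dot F_1=G(\eta)v-\dv(w\dot\eta),\qquad
\dot F_2+b\dot F_1=\alpha\dot\eta+w\cdot\nabla v,\\
\dot F_3=\dot h_X+(s-\nu)\dot h_Y+(\dot s-\dot\nu)(1+h_Y).
\end{gathered}
\end{equation}

\subsection{The formal solution}

\begin{lemma}\label{lem:formal}
For every $n$ there is a polynomial $\bu^{\rm app}$ in $\e$ and $\lambda$, with smooth real coefficients of the required parities, such that $\|F(\bu^{\rm app},\lambda)\|=O(\e^n)$ for complex $|\lambda|<2$, and
\begin{equation}\label{leading}
\begin{aligned}
\eta&=\tfrac23\e^2u+O(\e^4),&\quad \psi&=\tfrac23\e\varphi+O(\e^3),\\
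h&=\e^4h_0+O(\e^6),& \nu&=\e^2\rho+\e^4\nu_0+O(\e^6).
\end{aligned}
\end{equation}
Here $h_0$ and $\nu_0$ do not depend on $\lambda$.
\end{lemma}
\begin{proof}
Let $\Delta=\p_x^2+\p_y^2$. The partial sums of $\sum_j(-1)^j(Z+1)^{2j}\Delta^jf_0/(2j)!$ satisfy the bottom condition and are harmonic up to any prescribed order in $\e$. We can choose $f_0$ so that their trace is a given $f$ to that order. By the energy estimates of Lemma \ref{lem:DN}, when $\eta/\e^2$ and $f$ are bounded in $C^\infty$ the function $G(\eta)f$ has an asymptotic expansion in powers of $\e^2$. Its coefficients are differential polynomials, and it begins
\begin{equation}\label{shallow}
G(\eta)f=-\dv((1+\eta)\nabla f)-\tfrac13\Delta^2f+O(\e^6).
\end{equation}
For \eqref{shallow} to hold in $L^2$, bounds in $C^{50}$ are enough.

Take $\psi=\frac23\e(\varphi+\e^2\varphi_1+\cdots)$. The equation $F_2=0$ determines the series $\eta=c\psi_x-\frac12\psi_x^2+O(\e^6)$. Then
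\[
F_1=(c^2-1)\psi_{xx}-\psi_{yy}-\tfrac13\psi_{xxxx}-\tfrac32(\psi_x^2)_x+O(\e^7).
\]
The coefficient of $\e^5$ is $-\frac29$ times the left side of \eqref{profile}, so it vanishes. The coefficient of $\e^{5+2j}$ is $-\frac29\LL\varphi_j$ plus a known odd function which is polynomial in $\lambda$. Nondegeneracy provides $\varphi_j$.

Finally $s=\e^2\rho-\frac23\e^4\varphi_Y+O(\e^6)$. At each order, $F_3=0$ prescribes $\p_Xh_j-\nu_j$ to be a known even function. This can be solved because $U$ is Diophantine. We now truncate the series.
\end{proof}

We fix $D=700r$, and we fix $\bu^{\rm app}$ with $n=200D+1$.

\begin{definition}\label{def:adm}
Let $N\ge\e^{-20}$. An \emph{admissible family of level $N$} is a holomorphic map $\bu(\lambda)$ on a polydisc $|\lambda-\lambda^0|<1/N$, real for real $\lambda$ and with the required parities, such that:
\begin{itemize}
\item[(i)] $\bu$ has degree at most $N$, and $\|F(\bu(\lambda),\lambda)\|\le N^{-10D}$;
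\item[(ii)] $\|\bu-\bu^{\rm app}\|_r+\|\p_\lambda(\bu-\bu^{\rm app})\|_r\le\e^{10}-1/N$;
\item[(iii)] the center $\lambda^0=(\sigma^0,\rho^0)$ is real, $|\lambda^0|\le1-2/N$, and $\nu(\lambda^0)=0$.
\end{itemize}
\end{definition}

For example, $\Pi_N\bu^{\rm app}$ is admissible for $N=\e^{-20}$. Here we take $\sigma^0=0$ and use \eqref{leading} to solve $\nu=0$ for $\rho^0$.

\section{The linearized water wave operator}\label{sec:lin}

In this section we fix an admissible family of level $N$. The goal is to construct an approximate inverse of $dF$ at one well chosen value of $\lambda$.

By \eqref{leading} and (ii), the equation $\nu=0$ defines a real analytic curve $\rho=\rho(\sigma)$ for $|\sigma-\sigma^0|\le1/(2N)$, with $\rho=O(\e^2)$ and $\rho'=O(\e^4)$. We work on this curve, and $\p_\sigma$ denotes the derivative along it. From \eqref{matrix}, \eqref{leading} and \eqref{shallow} we get
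\begin{equation}\label{Aest}
\A=I+O(\e^2),\qquad \p_\sigma\A=2\e^2\operatorname{diag}(0,1,0)+O(\e^4),
\end{equation}
as well as
\[
w_1+1=O(\e^2),\qquad \p_\sigma w_1,\ \alpha-1,\ \p_\sigma\alpha,\ h=O(\e^4),\qquad \p_\sigma h=O(\e^6).
\]
These bounds hold in $C^{r-10}$. The constructions below lose fewer than $40$ further derivatives. Hence the bounds which they produce hold in $C^{50}$, and all coefficients belong to $\CC_{50}(N)$.

\subsection{Two changes of variables}
Put $s^\sharp=-h_X/(1+h_Y)$, and define $w^\sharp$ by $w^\sharp\cdot\nabla=\e w_1(\p_X+s^\sharp\p_Y)$. Then
\begin{equation}\label{straight}
(\p_X+s^\sharp\p_Y)(v\circ\Theta)=v_X\circ\Theta,\qquad \|s-s^\sharp\|_{C^1}\le CN^{-5D}.
\end{equation}
The estimate follows from $s-s^\sharp=F_3/(1+h_Y)$ and $\|F_3\|_3^2\le\|F_3\|\,\|F_3\|_6$. If we replace $w$ by $w^\sharp$ in \eqref{lin} and eliminate $\dot\eta$, we are left with the symmetric operator
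\[
Lv=G(\eta)v+\dv(\alpha^{-1}w^\sharp\,w^\sharp\cdot\nabla v).
\]

\begin{lemma}\label{lem:normal}
There is an odd diffeomorphism $\Psi=\mathrm{id}+O(\e^2)$ of $\T^2$ with the following property. The operator $M$ defined by $\langle Mv,f\rangle=\langle L(v\circ\Psi),f\circ\Psi\rangle$ has the form
\[
M=G_{\tilde\A}+\e^2\p_X\,m\,\p_X,
\]
where $\tilde\A$ satisfies \eqref{Aest}, $m=1+O(\e^2)$ and $\p_\sigma m=O(\e^4)$. For $\pm\ell>0$, the symbol of $G_{\tilde\A}$ satisfies
\begin{equation}\label{symbol}
\mathsf p(z,k)=\e^2m(z)\bigl(\chi|\ell|\pm\beta(z)\xi\bigr)+O(\xi^2/|\ell|),
\end{equation}
with a constant $\chi=1+O(\e^2)$ and a real function $\beta=O(\e)$.
\end{lemma}
\begin{proof}
First change variables by $\Theta$. This multiplies the horizontal part of $\nabla^\e$ by the matrix with rows $(1,h_X/\e)$ and $(0,1+h_Y)$. That matrix is $I+O(\e^3)$, and its $\sigma$-derivative is $O(\e^5)$, so \eqref{Aest} is preserved. By \eqref{straight}, the operator takes the required form, with the coefficient
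\[
m_0=\frac{w_1^2}{\alpha(1+h_Y)}\circ\Theta^{-1}
\]
in place of $m$. On the line $\xi=0$ the symbol equals $\e^2\mathsf p_0(z)|\ell|$, where $\mathsf p_0=1+O(\e^2)$ and $\p_\sigma\mathsf p_0=\e^2+O(\e^4)$.

Let $\chi^{1/2}$ be the mean of $(\mathsf p_0/m_0)^{1/2}$, and let $g$ be the odd solution of
\[
1+g_X=(\mathsf p_0/(\chi m_0))^{1/2}.
\]
Then $g=O(\e^2)$. Also $\p_\sigma g=O(\e^4)$, because the constant term of $\p_\sigma\mathsf p_0$ cancels against that of $\p_\sigma\chi$.

Now change variables by $\Xi(z)=z+g(z)U$. The corresponding matrix has rows $(1+g_X,0)$ and $(\e g_Y,1)$, so \eqref{Aest} is again preserved. Covectors with $\xi=0$ are unchanged. Hence, up to composition with $\Xi^{-1}$, the functions $m_0$ and $\mathsf p_0$ become $m_0(1+g_X)$ and $\mathsf p_0/(1+g_X)$. The second is $\chi$ times the first. Take $\Psi=\Xi\circ\Theta$. Then \eqref{symbol} is the Taylor expansion of the even function $\mathsf p$ in the variable $\e\xi$. The first derivative at $\xi=0$ is $O(\e^2)$, and the second derivative is $O(1/|\bk|)$.
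\end{proof}

\subsection{The motion of the small eigenvalues}
For an integer $K\ge N$, let $M_K$ be the restriction of $\Pi_KM$ to the odd functions of degree at most $K$.

\begin{proposition}\label{prop:motion}
If $v$ is real, $\|v\|=1$, and $M_Kv=\mathsf ev$ with $|\mathsf e|\le\e^5$, then $\langle(\p_\sigma M)v,v\rangle\ge\e^6$.
\end{proposition}
\begin{proof}
Suppose that this fails along a sequence $\e\to0$, with arbitrary families and arbitrary $N$, $K$ and $\sigma$. Put $\mathcal E=1+\|v_X\|^2$. Let $\Phi$ and $\Phi^0$ be the extensions \eqref{elliptic} of $v$ for $\tilde\A$ and for the identity matrix. Since
\begin{equation}\label{virial}
\langle G_{\tilde\A}v,v\rangle=\e^2\int mv_X^2+\mathsf e,
\end{equation}
we have $\|\nabla^\e\Phi\|^2\le C\e^2\mathcal E$. Differentiating the minimum which defines $G_{\tilde\A}$ gives
\[
\langle(\p_\sigma M)v,v\rangle=2\e^6\|\Phi_Y\|^2+O(\e^6\mathcal E).
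\]
Our assumption therefore gives $\|\Phi_Y\|^2\le C\mathcal E$. The same holds for $\Phi^0$, because $\|\nabla^\e(\Phi-\Phi^0)\|\le C\e^2\|\nabla^\e\Phi\|$. The Fourier coefficients of $\Phi^0$ are $\hat v_k\cosh(|\bk|\zeta)/\cosh|\bk|$, so
\begin{equation}\label{w1}
\sum\frac{\ell^2}{1+|\bk|}|\hat v_k|^2\le C\mathcal E .
\end{equation}

Next, \eqref{virial} gives $\sum|\bk|\tanh|\bk|\,|\hat v_k|^2=\e^2\|v_X\|^2+O(\e^4\mathcal E)$. Since $|\bk|^2=\e^2\xi^2+\e^4\ell^2$, this says that
\[
\sum\e^2\xi^2\Bigl(1-\frac{\tanh|\bk|}{|\bk|}\Bigr)|\hat v_k|^2
=\sum\e^4\ell^2\frac{\tanh|\bk|}{|\bk|}|\hat v_k|^2+O(\e^4\mathcal E).
\]
The right side is $O(\e^4\mathcal E)$ by \eqref{w1}. It follows that
\begin{equation}\label{w2}
\sum\xi^2\min(\xi^2,\e^{-2})|\hat v_k|^2\le C\mathcal E .
\end{equation}

Add the weights in \eqref{w1} and \eqref{w2}, and divide by $1+\xi^2$. For $|k|\ge R$ the result is at least $C^{-1}\min(R^{1/2},\e^{-2})$, as one sees by treating $|\xi|\ge R^{1/4}$ and $|\xi|\le R^{1/4}$ separately. Thus a subsequence of $v/\sqrt{\mathcal E}$ converges in the norm $(\|f\|^2+\|f_X\|^2)^{1/2}$. Its limit $v_\infty$ is odd and has norm one.

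Let $f$ be a fixed odd trigonometric polynomial. By \eqref{leading} and \eqref{shallow}, and since $\Psi\to\mathrm{id}$, we have in $L^2$
\[
\e^{-4}Mf\longrightarrow-f_{YY}-\tfrac13f_{XXXX}+\tfrac43af_{XX}-2(uf_X)_X=-\tfrac13\LL f .
\]
Since $K\to\infty$, eventually $\langle v,\e^{-4}Mf\rangle=\e^{-4}\mathsf e\langle v,f\rangle$, and this tends to zero. Hence $\LL v_\infty=0$, which contradicts nondegeneracy.
\end{proof}

\begin{corollary}\label{cor:good}
There is a point $\lambda^*$ of the curve at which $\|M_K^{-1}\|\le K^{12}$ for all integers $K\ge N$.
\end{corollary}
\begin{proof}
The symmetric matrix $M_K$ is analytic in $\sigma$, so its $O(K^2)$ eigenvalues can be labeled analytically. Each has derivative at least $\e^6$ whenever it lies in $[-\e^5,\e^5]$. So it lies in $[-K^{-12},K^{-12}]$ only on an interval of length at most $2\e^{-6}K^{-12}$. The total length excluded is $O(\e^{-6}N^{-9})$, which is less than $1/N$.
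\end{proof}

\subsection{Removing the truncation}
We next show that $M_K^{-1}$ does not move low frequencies to high ones. The reason is that the small divisors leave wide gaps.

\begin{lemma}\label{lem:gap}
Let $d(k)=\xi^2-\bar\beta\xi-\chi\ell$, with real constants $|\bar\beta|\le1$ and $\frac12\le\chi\le2$. For large $K$ there is an interval $I\subset[10K,11K]$ of length $K^{1/9}$ such that
\[
|d(k)|\ge K^{1/10}(1+\xi^2/K)\qquad\text{for all }k\in\Z^2\text{ with }\ell\in I .
\]
\end{lemma}
\begin{proof}
Consider the points $k$ with $10K\le\ell\le10K+K^{1/8}$ at which the inequality fails. They satisfy $K\le\xi^2\le100K$, and so $|d(k)|\le101K^{1/10}$. Suppose that two of them, $k\neq k'$, have $\xi\xi'>0$. Subtracting the values of $d$ gives $|\xi-\xi'|\le CK^{-3/8}$. But then $|k-k'|\le CK^{1/8}$, and the Diophantine condition gives $|\xi-\xi'|\ge C^{-1}K^{-1/4}$. This is impossible for large $K$. So there are at most two such points, and $I$ can be chosen to avoid them.
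\end{proof}

From now on $\lambda=\lambda^*$. We call a function \emph{negligible} if each of its Sobolev norms is $O(N^{-n})$ for every $n$, and we write $\equiv$ for equality up to negligible functions. A function is \emph{concentrated} on a set of frequencies if its part outside that set is negligible. All functions below have norm bounded by a power of $N$, and are concentrated in $|k|\le N^{300}$.

By Lemma \ref{lem:DN}(b), the operators $M$ and $G(\eta)$ enlarge the set of concentration by a distance of at most $N^2$. The same is true of multiplication by a function in $\CC_0(N)$.

We also use the following remark. Suppose that for all $k$ in a set $\Omega$,
\begin{equation}\label{dominant}
|\hat v_k|\le N^{-1}\max_{|l-k|\le3N^2}|\hat v_l|+O(N^{-n})\qquad\text{for every }n.
\end{equation}
Iterating this inequality shows that $v$ is negligible at the frequencies whose distance from $\Z^2\setminus\Omega$ exceeds $N^3$.

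\begin{proposition}\label{prop:local}
Let $K$ be an integer with $N^{100}\le K\le N^{201}$. Let $f$ be odd, of degree at most $K$, with $\|f\|\le1$. Then $v=M_{30K}^{-1}f$ satisfies $Mv\equiv f$.
\end{proposition}
\begin{proof}
We will construct a function $v'$ of degree at most $22K$ with $Mv'\equiv f$. Replacing $v'$ by its odd part, we get $M_{30K}(v-v')\equiv0$. Then $v\equiv v'$ by Corollary \ref{cor:good}, and the proposition follows.

By Lemma \ref{lem:DN}(c), we have $-(\e^2m)^{-1}Me^{ik\cdot z}=(\xi^2+O(\e^{-2}|k|))e^{ik\cdot z}$ in $L^2$ for $k\neq0$. The function $m^{-1}Mv$ is negligible for $2K\le|k|\le29K$. On the part of this annulus where $|\xi|\ge K^{2/3}$, the diagonal term $\xi^2$ dominates the $O(N^4)$ other entries of its row which are not negligible. Thus \eqref{dominant} holds there. In particular $v$ is negligible for $3K\le|k|\le28K$ and $|\xi|\ge2K^{2/3}$. It follows that $v_0=\Pi_{20K}v$ satisfies
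\[
Mv_0\equiv f+f_++f_-,
\]
where $f_\pm$ has its frequencies in $\{|\xi|\le K,\ 18K\le\pm\ell\le21K\}$.

Let $\bar\beta$ be the mean of $\beta$, and put
\[
E_\pm=m^{-1/2}\exp\bigl(\pm\tfrac i2\p_X^{-1}(\beta-\bar\beta)\bigr),\qquad
M_\pm=-(\e^2mE_\pm)^{-1}ME_\pm .
\]
The differential part of $M$ contributes to $M_\pm e^{ik\cdot z}$ the factor
\[
\xi^2-i\xi\,\p_X\ln(mE_\pm^2)+O(1)=\xi^2\pm(\beta-\bar\beta)\xi+O(1).
\]
Together with \eqref{symbol} and Lemma \ref{lem:DN}(c), this gives, for $\pm\ell\ge K$,
\[
M_\pm e^{ik\cdot z}=\bigl(d(\pm k)+O(\e^{-2}(1+\xi^2/K))\bigr)e^{ik\cdot z}\quad\text{in }L^2 .
\]

Put $y_\pm=v_0/E_\pm$, and take $I$ from Lemma \ref{lem:gap}. The function $M_\pm y_\pm$ is negligible on the strip $\pm\ell\in I$. In a row of $M_\pm$ indexed by this strip, the diagonal term $d(\pm k)$ has modulus at least $N^{10}(1+\xi^2/K)$. The other entries which are not negligible have total modulus $O(N^6(1+\xi^2/K))$. So \eqref{dominant} holds for $y_\pm$ on the strip, and $y_\pm$ is negligible on its middle half.

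Let $\Pi^\pm$ project onto the frequencies for which $\pm\ell$ exceeds the midpoint of $I$. What we have just proved gives
\[
M_\pm\Pi^\pm y_\pm\equiv\Pi^\pm M_\pm y_\pm\equiv-(\e^2mE_\pm)^{-1}f_\pm .
\]
That is, $v_\pm=E_\pm\Pi^\pm y_\pm$ satisfies $Mv_\pm\equiv f_\pm$. The functions $v_\pm$ are concentrated in $|k|\le21K$. We may therefore take $v'=\Pi_{22K}(v_0-v_+-v_-)$.
\end{proof}

\begin{corollary}\label{cor:inverse}
Let $K$ be an integer with $N^{100}\le K\le N^{200}$. There is a real linear map $T_K$, defined on the triples $f$ of degree at most $K$ with the parities of $F$, such that $T_Kf$ has the parities of $\bu$, has degree at most $CK$, and satisfies
\[
\|T_Kf\|_r\le N^{600r}\|f\|,\qquad
\|dF(\bu(\lambda^*),\lambda^*)T_Kf-f\|\le N^{-D}\|f\| .
\]
\end{corollary}
\begin{proof}
Let $\|f\|=1$. Composition with $\Psi^{\pm1}$ or $\Theta^{\pm1}$ takes a function concentrated in $|k|\le K'$, where $K'\ge K$, to one concentrated in $|k|\le2K'$. Indeed these maps are $C^1$-close to the identity, so each integration by parts in the relevant Fourier integrals gains a factor $O(N/|k|)$.

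We solve \eqref{lin} with $\dot F=f$, and with $w^\sharp,s^\sharp$ in place of $w,s$. The first two equations become
\[
Lv=f_1+\dv\bigl(\alpha^{-1}(f_2+bf_1)w^\sharp\bigr),\qquad
\alpha\dot\eta=f_2+bf_1-w^\sharp\cdot\nabla v .
\]
After the change of variables $\Psi$, the first is an equation for $M$ whose right side is concentrated in $|k|\le4K$. Proposition \ref{prop:local} solves it up to a negligible error, with $\|v\|\le CK^{13}$. This determines $\dot\eta$ and $\dot\psi$. It also determines $\dot s$, which is obtained from them by applying $G(\eta)$ and differential operators. Thus $\dot s$ is concentrated in $|k|\le CK$, and $\|\dot s\|\le CK^{14+r}$.

By \eqref{straight}, the third equation prescribes
\[
\p_X(\dot h\circ\Theta^{-1})-\dot\nu\,(1+h_Y)\circ\Theta^{-1}
\]
to be a known even function. Its mean determines $\dot\nu$, and then $\p_X^{-1}$ gives $\dot h$.

Finally we truncate at degree $CK$, which is a negligible change. The result has $H^r$ norm at most $CK^{16+2r}\le N^{600r}$. By \eqref{straight}, the error made in replacing $w,s$ by $w^\sharp,s^\sharp$ is at most $CN^{-5D+600r}$.
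\end{proof}

\section{The proof of Theorem \ref{th:persist}}\label{sec:iter}

The norm of $T_K$ is a large power of $N$, so one Newton step would not be enough. Instead we make many steps with the same derivative.

\begin{proposition}\label{prop:step}
Given an admissible family $\bu$ of level $N$, there is an admissible family $\bu_+$ of level $N_+=N^D$, defined on a smaller polydisc, with $\|\bu_+-\bu\|_r\le N_+^{-9}$.
\end{proposition}
\begin{proof}
Fix an integer $J\ge10D^2$, and let $K_j=\lceil N^{100+99j/J}\rceil$. For $|\lambda-\lambda^*|<3/N_+$, put $\bu^0=\bu(\lambda)$ and
\[
\bu^{j+1}=\bu^j-T_{K_j}\Pi_{K_j}F(\bu^j,\lambda),\qquad 0\le j<J .
\]
These maps are holomorphic, and real for real $\lambda$. We claim that
\[
\|F(\bu^j,\lambda)\|\le N^{-10D-j}\qquad\text{for }0\le j\le J.
\]

Assume this up to some $j<J$. Then all the iterates up to $\bu^{j+1}$ lie within $2N^{600r-10D}\le N_+^{-9}$ of $\bu^0$ in $H^r$. On the segment from $\bu^j$ to $\bu^{j+1}$, the operator $dF$ therefore differs from $dF(\bu(\lambda^*),\lambda^*)$ by $O(N^{-D})$. Corollary \ref{cor:inverse} gives
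\[
\|F(\bu^{j+1},\lambda)\|\le CN^{600r-D}\|F(\bu^j,\lambda)\|+\|(1-\Pi_{K_j})F(\bu^j,\lambda)\| .
\]
The degree of $\bu^j$ is at most $CN^{-99/J}K_j$. So by \eqref{tail}, once $N$ is large in terms of $J$,
\begin{equation}\label{contract}
\|F(\bu^{j+1},\lambda)\|\le N^{-2}\|F(\bu^j,\lambda)\|+N^{-10D-J-1}.
\end{equation}
This proves the claim. For $J=10D^2$, the condition on $N$ holds because $\e$ is small.

Put $\bu_+=\bu^J$. Its degree is at most $CN^{200}\le N_+$, and its residual is at most $N_+^{-10D}$. This is (i). By the Cauchy estimates, $\|\p_\lambda(\bu_+-\bu)\|_r\le CN_+^{-8}$ for $|\lambda-\lambda^*|<2/N_+$. This gives (ii). Finally $|\nu_+(\lambda^*)|\le N_+^{-9}$ and $\p_\rho\nu_+\ge\e^2/2$ at real points. So $\nu_+$ has a real zero within $N_+^{-8}$ of $\lambda^*$. We take it as the new center, which gives (iii).
\end{proof}

We now prove Theorem \ref{th:persist}.

\begin{proof}
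Start from the family of level $N_0=\e^{-20}$, and apply Proposition \ref{prop:step} repeatedly. We get families $\bu_i$ of levels $N_i=N_0^{D^i}$, whose polydiscs shrink to a real point $\lambda$. The sequence $\bu_i(\lambda)$ converges in $H^r$ to a zero of $F$ which lies within $\e^{10}$ of $\bu^{\rm app}$. With \eqref{leading}, this gives the stated asymptotics.

To obtain a smooth limit, we let $J=J_i$ tend to infinity slowly enough that \eqref{contract} remains valid. Then $\|F(\bu_i,\lambda)\|=O(N_i^{-n})$ for every $n$ as $i\to\infty$. By \eqref{contract}, the same holds for $\|\bu_{i+1}-\bu_i\|_r$. Since $\bu_{i+1}-\bu_i$ has degree at most $N_i^D$, the sequence converges in every Sobolev norm.
\end{proof}

\section{Nondegeneracy of the solutions of genus two}\label{sec:nondeg}

In this section we fix a Diophantine vector $U$ with $U_1,U_2>0$, and we let the other data vary. Substituting \eqref{theta} in \eqref{KP} shows that $\varphi=2\p_X\ln\vartheta$ solves
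\begin{equation}\label{Qeq}
\varphi_{XXXX}+3(\varphi_X^2)_X+Q(\p_z)\varphi=0,
\end{equation}
where
\begin{equation}\label{Qform}
Q(k)=3(V\cdot k)^2-4\xi\,(W\cdot k)+6C_0\xi^2 .
\end{equation}

Let $\ell_0=U_1k_2-U_2k_1$. Any quadratic form can be written as $Q=\mu\ell_0^2+\xi\cdot(\text{linear form})$. For \eqref{Qform}, the number $\mu$ is a fixed positive multiple of $\det(U,V)^2$. If $Q$ is real and $\mu>0$, then completing the square gives $Q=3(V'\cdot k)^2-4a\xi^2$, with $V'$ independent of $U$. In that case $\varphi$ is a profile for $(U,V',a)$. We write $\LL$ for the linearization of \eqref{Qeq}, also for complex $Q$ and $\varphi$.

\subsection{Analytic families}
Let $\HH$ be the Hilbert space of odd functions with $\sum(\xi^4+\ell_0^2)|\hat v_k|^2<\infty$. The map $\p_X\colon\HH\to L^2$ is compact, and $\HH\subset H^1$. Identifying $\HH$ with its dual, we can therefore write the operator $\LL\colon\HH\to\HH^*$ as
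\begin{equation}\label{pencil}
(1+\mu)^{-1}\LL=\mathcal M-t+\KK,\qquad t=\frac{\mu}{1+\mu}.
\end{equation}
Here $\mathcal M$ is the self-adjoint multiplier $\xi^4/(\xi^4+\ell_0^2)$, and $\KK$ is compact. In particular $\LL$ is Fredholm of index zero when $\im\mu>0$.

\begin{definition}
An \emph{analytic family} is a family of real odd solutions $(\varphi,Q)$ of \eqref{Qeq}, jointly real analytic in $z$ and in a parameter ranging over a connected open subset of $\R^n$, such that $\mu>-1$ and $d\mu\ne0$ everywhere. A parameter value is \emph{good} if each of its complex neighborhoods contains a point at which $\im\mu>0$ and $\LL\colon\HH\to\HH^*$ is invertible.
\end{definition}

\begin{proposition}\label{prop:family}
If one point of an analytic family is good, then all points are good. In this case almost every member of the family with $\mu>0$ is a nondegenerate profile.
\end{proposition}
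\begin{proof}
Near a real point, choose analytic coordinates $(t,t')$ with $t$ as in \eqref{pencil}. The part of a small polydisc where $\im t>0$ is connected. By the analytic Fredholm theorem, $\LL$ is invertible there either nowhere, or outside a proper analytic subset. Thus being good is a locally constant property, and the first assertion follows. Moreover, for almost every real $t'$, the operator is invertible for some $t$ in the half-disc. Fix such a $t'$.

\emph{Step 1. Solvability in distributions.} Work on a slightly smaller disc. Since $\KK(t)$ is compact and holomorphic, there is a Fourier projection $\Pi$ of finite rank such that $\KK_0=\Pi\KK\Pi$ satisfies $\|\p_t(\KK-\KK_0)\|\le\frac12$. Both operators are self-adjoint for real $t$. Hence the imaginary part of $\mathcal M-t+\KK-\KK_0$ is at most $-\frac12\im t$. This operator has an inverse $R(t)$ on the half-disc, and $\im\langle R(t)f,f\rangle\ge0$ for all $f$.

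We use three classical facts \cite{Dur}, transferred to the half-disc by a conformal map. A holomorphic function with values in a closed half-plane $\{\im\ge0\}$ lies in the Hardy space of exponent $\frac12$, with a bound in terms of its value at one point. The non-tangential maximal function of such a function lies in $L^{1/2}$. A nonzero function of the Nevanlinna class has nonzero boundary values almost everywhere.

By polarization, the entries $R_{kl}$ of $R$ in the orthonormal Fourier basis of $\HH$ are uniformly bounded in the Hardy space. Therefore
\[
\sum_{k,l}|k|^{-3}|l|^{-3}\sup_{y}|R_{kl}(t+iy)|^{1/2}<\infty
\]
for almost every real $t$, where the supremum is over small $y>0$. Next, the determinant of $1+\KK_0R\Pi$ on the range of $\Pi$ lies in the Nevanlinna class. It vanishes exactly where $\LL$ is not invertible, so it is not identically zero. Finally,
\[
(\mathcal M-t+\KK)^{-1}=R-R(1+\KK_0R\Pi)^{-1}\KK_0R .
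\]
So for almost every real $t$, the entries of this inverse at $t+iy$ are $O(|k|^6|l|^6)$ as $y\to0$. Fix such a $t$ with $\mu>0$, and take weak limits. We find an integer $n_0$ such that for every smooth odd $f$, the equation $\LL v=f$ has an odd solution with $\|v\|_{-n_0}\le C\|f\|_{n_0}$. By duality,
\begin{equation}\label{apriori}
\|g\|_{-n_0}\le C\|\LL g\|_{n_0}\qquad\text{for all smooth odd }g.
\end{equation}

\emph{Step 2. The solution $v$ is smooth.} Complete the square in $Q$, and use the notation of Definition \ref{def:profile}. The principal symbol of $\LL$ is $\xi^4$, so $\hat v_k$ decays rapidly in the cone $|\xi|\ge|\ell|$. After subtracting a smooth function from $v$, we may assume that $\hat v_k=0$ there.

Apply Lemma \ref{lem:gap} with $K=2^j$, $\bar\beta=0$ and $\chi=\sqrt3$. We get intervals $I_j$, with midpoints $\ell_j$, such that
\[
|\xi^4-3\ell^2|\ge K^{1/10}(\xi^2+K)\qquad\text{when }|\ell|\in I_j .
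\]
The other terms in the corresponding row of $\LL$ have total modulus $O(1+\xi^2)$. Those at distance more than $K^{1/20}$ from the diagonal contribute $O(K^{-n})$ to the equation, for every $n$. Iterating as in \eqref{dominant}, we find that $\hat v_k=O(K^{-n})$ when $|\ell|$ lies in the middle half of $I_j$.

Let $g_j$ be the part of $v$ with $\ell_j<|\ell|\le\ell_{j+1}$. It has degree $O(2^j)$. Since $v$ is rapidly small near both cuts, $\|\LL g_j\|_{n_0}=O(2^{-jn})$ for every $n$. By \eqref{apriori}, all Sobolev norms of $g_j$ obey the same bound. Hence $v$ is smooth.
\end{proof}

\subsection{Waves of small amplitude}
Put $q_j=e^{-B_{jj}/2}$ and $q_{12}=e^{-B_{12}}$. The coefficients of $\vartheta$ are then $q_1^{k_1^2}q_2^{k_2^2}q_{12}^{k_1k_2}$, and they make sense for $q_1,q_2$ near zero. Equation \eqref{Qeq} is equivalent to the Hirota equation $(D_X^4+Q(D_z)+d_0)\vartheta\cdot\vartheta=0$ for some constant $d_0$. As in \cite{Dub}, the Fourier coefficients of the latter give four linear equations for $Q$ and $d_0$:
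\begin{equation}\label{hirota}
\sum_{k\equiv\delta\bmod2}(\xi^4-Q(k)+d_0)\,q_1^{(k_1^2-\delta_1)/2}q_2^{(k_2^2-\delta_2)/2}q_{12}^{k_1k_2/2}=0,\qquad\delta\in\{0,1\}^2 .
\end{equation}

\begin{lemma}\label{lem:small}
Let $q^0>0$ and $q^0\ne1$. Near $(q_1,q_2,q_{12})=(0,0,q^0)$, the system \eqref{hirota} has a unique solution, which is holomorphic. If $\mu>-1$ at this point, then we obtain an analytic family, and its points are good.
\end{lemma}
\begin{proof}
Write $S(k)=\xi^4-Q(k)$ and $Q=Q_{11}k_1^2+2Q_{12}k_1k_2+Q_{22}k_2^2$. At $q_1=q_2=0$ the system reads
\[
d_0=0,\qquad Q_{jj}=U_j^4,\qquad q_{12}S(1,1)+S(1,-1)=0 .
\]
It is nonsingular for $q_{12}\ne1$. Since $S(1,1)+S(1,-1)=12U_1^2U_2^2$, the entry $Q_{12}$ is a nonconstant M\"obius function of $q_{12}$. As $U_1U_2\neq0$, this gives $d\mu\ne0$.

Fix a complex $q_{12}$ near $q^0$ for which $\im\mu>0$ at $q_1=q_2=0$. Let $Q^0$ be the corresponding form. Since $Q^0_{12}$ is not real, $S(k)$ vanishes for $k\ne0$ only at $(\pm1,0)$ and $(0,\pm1)$. So at $(\varphi,Q)=(0,Q^0)$, the kernel of the Fredholm operator $\LL$ is spanned by $\sin z_1$ and $\sin z_2$.

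The left side of \eqref{Qeq} is a holomorphic map $\HH\to\HH^*$. Indeed $\HH\subset L^\infty$, because $\sum_{k\neq0}(\xi^4+\ell_0^2)^{-1}<\infty$, and $\|v_X\|_{L^4}^2\le3\|v\|_{L^\infty}\|v_{XX}\|$. We may thus apply the Lyapunov--Schmidt reduction. For $u=\varphi_X$ the equation is $S(k)\hat u_k=3\xi^2(\widehat{u^2})_k$. Write $u=A_1\cos z_1+A_2\cos z_2+\cdots$. At $Q=Q^0$ the terms of second order are
\[
\sum_j\frac{A_j^2}{2U_j^2}\cos2z_j+A_1A_2\sum_\pm\gamma_\pm\cos(z_1\pm z_2),\qquad
\gamma_\pm=\frac{3(U_1\pm U_2)^2}{S(1,\pm1)} .
\]
Hence the reduced equations are
\[
A_j\Bigl(\frac{U_j^4-Q_{jj}}{3U_j^2}-\sum_l\Lambda_{jl}A_l^2\Bigr)+O(|A|^4+|A|^3|Q-Q^0|)=0,
\]
with $\Lambda_{jj}=1/(2U_j^2)$ and $\Lambda_{12}=\Lambda_{21}=\gamma_++\gamma_-$. The determinant of $\Lambda$ is a rational function of $Q^0_{12}$ with a nonzero limit at infinity. So we may choose $q_{12}$ such that $\det\Lambda\ne0$.

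Now take $q_1=q_2=q$ small. Then $A_j=-4U_j^2q+O(q^2)$ and $Q-Q^0=O(q^2)$. The reduced equations hold, so the expression in parentheses is $O(q^3)$. Their Jacobian determinant with respect to $(A_1,A_2)$ is therefore
\[
4A_1^2A_2^2\det\Lambda+O(q^5).
\]
This is nonzero for small $q\ne0$, which means that $\LL$ is invertible. So $(0,0,q^0)$ is good, and Proposition \ref{prop:family} finishes the proof.
\end{proof}

\subsection{Slit domains}
It remains to join an arbitrary solution of genus two to waves of small amplitude within an analytic family. We use the quasi-momentum as a conformal map, as in \cite{Kr2}.

Let $dp$ be the differential with zero $a$-periods and principal part $d\kappa$. On the half of $\Gamma$ where $\im\kappa>0$, its integral $p$ is single-valued. It has one simple pole, at $P_\infty$, and $\im p$ is constant on each oval. Normalize $p$ to be real on $\Gamma_0$. By the argument principle, $p$ maps this half of $\Gamma$ conformally onto the upper half-plane minus two slits
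\[
[e_1,e_2]+iU_1/2,\qquad[e_3,e_4]+iU_2/2 ,
\]
where the cycles are oriented so that $U_j>0$. Conversely, the double of any such domain is an M-curve of genus two.

For our fixed $U$ we have $U_1\neq U_2$. So $e=(e_1,\dots,e_4)$ is restricted only by $e_1<e_2$ and $e_3<e_4$. The matrix $B$ depends analytically on $e$, and so do $\varphi$ and $Q$. None of them depends on the lower order terms of $\kappa=p+O(1)$, so we take $\kappa=p$. Let $\mathcal S^\pm$ be the two convex sets of parameters on which $\pm(e_1+e_2-e_3-e_4)>0$.

\begin{lemma}\label{lem:rauch}
On $\mathcal S^\pm$ we have $\mu>0$ and $d\mu\ne0$.
\end{lemma}
\begin{proof}
Let $\iota$ be the hyperelliptic involution. It acts by $-1$ on homology, so it preserves each oval. Write $\omega_j=f_j(1/\kappa)\,d(1/\kappa)$. By the bilinear relations, $U$ and $V$ are nonzero constant multiples of $(f_j(0))_j$ and $(f_j'(0))_j$. Hence $\omega=U_1\omega_2-U_2\omega_1$ has the divisor $P_\infty+\iota P_\infty$, which lies on $\Gamma_0$. Also $\det(U,V)=0$ only if $\iota P_\infty=P_\infty$.

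In that case $\iota^*dp=-dp$, and $\iota$ followed by complex conjugation is a reflection of the slit domain in a vertical line. The slits have different heights, so each is preserved, and $e_1+e_2=e_3+e_4$. This proves that $\mu>0$ on $\mathcal S^\pm$.

The four zeros $P_1,\dots,P_4$ of $dp$ are the ends of the slits. Let $\Omega=p^2+O(1)$ be the abelian integral with zero $a$-periods and $b$-periods $iV$. We follow the usual proof of Rauch's formulas, and differentiate $\Omega$ with respect to $e_j$ at fixed $p$. The result is an abelian integral with zero $a$-periods and $b$-periods $i\,\p V/\p e_j$. It is regular at $P_\infty$. In the local parameter $(p-p(P_j))^{1/2}$, one sees that its only singularity is the principal part of $-d\Omega/dp$ at $P_j$. The bilinear relations give
\[
\frac{\p}{\p e_j}\det(U,V)=\mathrm{const}\cdot\operatorname*{Res}_{P_j}\frac{\omega\,d\Omega}{dp},
\]
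with a nonzero constant.

Since $P_j\notin\Gamma_0$, we have $\omega(P_j)\ne0$. So if all four derivatives vanished, $d\Omega$ would vanish at every zero of $dp$. Then $d\Omega/dp$ would be a meromorphic function with a single simple pole, at $P_\infty$. This is impossible in genus two.
\end{proof}

\begin{theorem}\label{th:nondeg}
For every Diophantine $U$ with $U_1,U_2>0$, and for almost every $e$, the function $\varphi=2\p_X\ln\vartheta$ is a nondegenerate profile.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:rauch}, each of $\mathcal S^\pm$ parametrizes an analytic family. By Proposition \ref{prop:family}, it suffices to find one good point in each.

Shrink the slits, within $\mathcal S^\pm$, to distinct points $p_1,p_2$ of the upper half-plane. The curve degenerates to the sphere with $p_j$ and $\bar p_j$ identified. By \cite[Chapter III]{Fay},
\[
q_1,q_2\to0,\qquad q_{12}\to|p_1-p_2|^2/|p_1-\bar p_2|^2\in(0,1).
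\]
The limiting value of $\mu$ is non-negative. So for short slits, our solutions belong to the family of Lemma \ref{lem:small}, all of whose points are good.

By Torelli's theorem, $B$ determines $\Gamma$. Then $U$ determines $P_\infty$ up to $\iota$, and hence determines the slit domain up to translation and finitely many choices. The analytic map $e\mapsto(q_1,q_2,q_{12})$ thus has one-dimensional fibers, so it has rank three on a dense set. At a point of that set its complexification is an open map. Any such point with short slits is therefore good.
\end{proof}

\section{The realization problem for KP solutions}\label{sec:real}

\subsection{The proof of Theorem \ref{th:main}}

\begin{proof}
Take a solution \eqref{theta}, and consider its slit domain. Perturb the heights of the slits so that $U$ becomes Diophantine. Then perturb their ends so that Theorem \ref{th:nondeg} applies. Keep $z^0$ fixed, and keep $\kappa$ the same function of $p$. The quantities $B,U,V,W,C_0$ vary continuously, so the perturbed solutions converge locally uniformly to the given one. By Lemma \ref{lem:sym}, we may therefore assume that $\varphi=2\p_X\ln\vartheta$ is a nondegenerate profile.

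Write $Q=3(V'\cdot k)^2-4a\xi^2$, with $V'=V-\gamma U$. By Theorem \ref{th:persist}, the solution $\varphi_X(U(X+aT)+V'Y)$ is realized by steady waves. The symmetries of Lemma \ref{lem:sym} restore the values of $V$, $C_0$ and $z^0$. They preserve $Q$, so by \eqref{Qform} they restore $W$ as well. Thus \eqref{theta} is realized by steady waves.
\end{proof}

\subsection{The proof of Corollary \ref{cor:sol}}
Let $A\in(Gr_{k,n})_{\ge0}$. An index which lies in every basis of the matroid of $A$, or in no basis, affects $\tau_A$ only through an exponential factor and a positive rescaling of the $e^{\theta_j}$. After deleting such indices, a cell of dimension two is of one of two kinds.
\begin{itemize}
\item[(X)] The matroid has two components $\{i,j\}$ and $\{i',j'\}$, which do not cross. Then
\begin{equation}\label{X}
\tau_A=\sum_{l\in\{i,j\}}\ \sum_{l'\in\{i',j'\}}c_lc_{l'}|\kappa_l-\kappa_{l'}|\,e^{\theta_l+\theta_{l'}},\qquad c_l,c_{l'}>0 .
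\end{equation}
\item[(Y)] The cell is the top cell of $(Gr_{1,3})_{\ge0}$ or $(Gr_{2,3})_{\ge0}$. Then $\tau_A$ is a sum of three exponentials with positive coefficients.
\end{itemize}

\begin{proof}
We first show that \eqref{X} gives a limit of solutions of genus two. This is the classical degeneration of \cite[Chapter IIIb, \S5]{Mu}; see \cite{AG} for general positroid cells. Identify $\kappa_i$ with $\kappa_j$, and $\kappa_{i'}$ with $\kappa_{j'}$, on the Riemann sphere. Open the first node by gluing along $(\kappa-\kappa_i)(\kappa'-\kappa_j)=-\delta$ with $\delta>0$, and open the second in the same way. The gluings preserve the upper half-plane and the pairs do not cross, so the result is an M-curve.

Poisson summation writes $\vartheta(z)$ as a Gaussian times $\sum_ke^{-k\cdot B'k/2+k\cdot z'}$, where $z'$ is an invertible real linear function of $z$. After a change of basis of $\Z^2$, this sum is the theta function for which the vanishing cycles are the $a$-cycles. As $\delta\to0$ we have $B'_{jj}\to\infty$, while $e^{-B'_{12}}$ tends to the cross-ratio of the four points. Shift $z'_j$ by $B'_{jj}/2$. Then only the terms with $k\in\{0,1\}^2$ survive, and the solutions converge locally uniformly to the one given by \eqref{X}. The remaining real phases give arbitrary positive $c_l$.

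Now take the pairs $\{1,2\}$ and $\{3,4\}$, and let $\kappa_3\to\kappa_2$. With the $c_l$ fixed, the term $e^{\theta_2+\theta_3}$ disappears, and we get all solitons from the top cell of $(Gr_{2,3})_{\ge0}$. If instead $c_1$ and $c_4$ are proportional to $\kappa_3-\kappa_2$, then after rescaling the term $e^{\theta_1+\theta_4}$ disappears, and we get those from $(Gr_{1,3})_{\ge0}$. Cells of lower dimension are obtained by letting coefficients tend to zero. Theorem \ref{th:main} and Lemma \ref{lem:sym} now give the first assertion.

Conversely, suppose that the $\kappa_j$ are algebraically independent and that $u_A$ is realized by steady waves. Then $u_A$ is regular, so $A\in(Gr_{k,n})_{\ge0}$ by \cite{KW}. Each steady wave is invariant under translations along some line in $(X,Y,T)$-space. Passing to a subsequence, we see that $u_A$ is invariant along some vector $(n_1,n_2,n_3)\ne0$.

Put $P(\kappa)=n_1\kappa+n_2\kappa^2+n_3\kappa^3$. At $Y=T=0$, such a translation multiplies $\tau_A$ by the exponential of an affine function of $X$. The sums $\sum_{i\in I}\kappa_i$ are distinct, so comparing coefficients shows that $\sum_{i\in I}P(\kappa_i)$ is the same for all bases $I$. Hence $P(\kappa_i)$ is constant on each connected component of the matroid.

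Choose a spanning tree on each component. Three edges of the resulting forest would give three linear equations $P(\kappa_i)=P(\kappa_j)$ for $(n_1,n_2,n_3)$. Their determinant is a nonzero polynomial in the $\kappa_j$. To see this, identify vertices so that the three edges form a tree on four points, and note that a nonconstant cubic cannot take one value four times. By algebraic independence, the forest has at most two edges. So the matroid is of kind (X) or (Y), or its cell has dimension less than two.
\end{proof}

\begin{remark}
The waves which converge to a soliton are doubly periodic, with periods tending to infinity, so the convergence is local. We do not construct waves with finitely many solitary ends. For special $\kappa_j$ there are also steady solitons from cells of higher dimension, namely multi-solitons of the Boussinesq equation. Theorem \ref{th:persist} is not restricted to genus two, but applying it to these solitons would require an analogue of Theorem \ref{th:nondeg} in higher genus, which we have not proved.
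\end{remark}

\begin{thebibliography}{99}

\bibitem{AG} S. Abenda and P. G. Grinevich, Reducible M-curves for Le-networks in the totally-nonnegative Grassmannian and KP-II multiline solitons, Selecta Math. 25 (2019), no. 43.

\bibitem{AM} T. Alazard and G. M\'etivier, Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves, Comm. Partial Differential Equations 34 (2009).

\bibitem{BB} M. Berti and P. Bolle, Quasi-periodic solutions with Sobolev regularity of NLS on $\T^d$ with a multiplicative potential, J. Eur. Math. Soc. 15 (2013).

\bibitem{CN} W. Craig and D. Nicholls, Traveling two and three dimensional capillary gravity water waves, SIAM J. Math. Anal. 32 (2000).

\bibitem{CW} W. Craig and C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, Comm. Pure Appl. Math. 46 (1993).

\bibitem{Dub} B. A. Dubrovin, Theta functions and non-linear equations, Russian Math. Surveys 36 (1981).

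\bibitem{DN} B. A. Dubrovin and S. M. Natanzon, Real theta-function solutions of the Kadomtsev--Petviashvili equation, Math. USSR Izv. 32 (1989).

\bibitem{Dur} P. Duren, \emph{Theory of $H^p$ spaces}, Academic Press, 1970.

\bibitem{Fay} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{FMT} R. Feola, R. Montalto and S. Terracina, Time quasi-periodic three-dimensional traveling gravity water waves, arXiv:2509.10318.

\bibitem{FH} K. O. Friedrichs and D. H. Hyers, The existence of solitary waves, Comm. Pure Appl. Math. 7 (1954).

\bibitem{GLLWY} C. Gui, S. Lai, Y. Liu, J. Wei and W. Yang, From KP-I lump solution to travelling wave of 3D gravity capillary water wave problem, arXiv:2509.06084.

\bibitem{HMSS} J. Hammack, D. McCallister, N. Scheffner and H. Segur, Two-dimensional periodic waves in shallow water. Part 2. Asymmetric waves, J. Fluid Mech. 285 (1995).

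\bibitem{HSS} J. Hammack, N. Scheffner and H. Segur, Two-dimensional periodic waves in shallow water, J. Fluid Mech. 209 (1989).

\bibitem{IP1} G. Iooss and P. I. Plotnikov, Small divisor problem in the theory of three-dimensional water gravity waves, Mem. Amer. Math. Soc. 200 (2009).

\bibitem{IP2} G. Iooss and P. I. Plotnikov, Asymmetrical three-dimensional travelling gravity waves, Arch. Ration. Mech. Anal. 200 (2011).

\bibitem{Ko} Y. Kodama, KP solitons in shallow water, J. Phys. A 43 (2010).

\bibitem{KW} Y. Kodama and L. Williams, The Deodhar decomposition of the Grassmannian and the regularity of KP solitons, Adv. Math. 244 (2013); arXiv:1204.6446.

\bibitem{Kr} I. M. Krichever, Methods of algebraic geometry in the theory of non-linear equations, Russian Math. Surveys 32 (1977).

\bibitem{Kr2} I. M. Krichever, Spectral theory of two-dimensional periodic operators and its applications, Russian Math. Surveys 44 (1989).

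\bibitem{La} D. Lannes, \emph{The water waves problem: mathematical analysis and asymptotics}, Amer. Math. Soc., 2013.

\bibitem{Li} W. Littman, On the existence of periodic waves near critical speed, Comm. Pure Appl. Math. 10 (1957).

\bibitem{LYY} H. Liu, Z. You and X. Yuan, A parameterization of small amplitude KP finite gap solutions via classical Schottky uniformization and persistence of one and two gap solutions, arXiv:2608.20721.

\bibitem{MM} A. Malchiodi and M. Montenegro, Boundary concentration phenomena for a singularly perturbed elliptic problem, Comm. Pure Appl. Math. 55 (2002).

\bibitem{Mu} D. Mumford, \emph{Tata lectures on theta II}, Birkh\"auser, 1984.

\bibitem{PQ} R. L. Pego and J. R. Quintero, A host of traveling waves in a model of three-dimensional water-wave dynamics, J. Nonlinear Sci. 12 (2002).

\bibitem{RS} J. Reeder and M. Shinbrot, Three-dimensional, nonlinear wave interaction in water of constant depth, Nonlinear Anal. 5 (1981).

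\bibitem{Ya} D. R. Yafaev, \emph{Mathematical scattering theory: general theory}, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
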